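\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Quantum Teams and the Detection Loophole in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Massar \cite{massar} showed that the detection efficiency needed for a Bell test can be made small by making the dimension large. He also argued that in each fixed dimension there should be a positive efficiency below which every experiment has a local model. We prove that this is true up to dimension three and false from dimension four on. All measurements on all states of two qutrits have a local model at efficiency $1/60$. Every pure state of Schmidt rank at least four violates a finite Bell inequality at every efficiency $\eta>0$. From Schmidt rank five on, $O(\eta^{-12})$ settings suffice and noise of order $\eta^3$ is tolerated. Almost every pure state of six qubits is also non-local at every efficiency, under single-qubit measurements. The proofs combine the quantum teams of Hyttinen, Paolini and V\"a\"an\"anen \cite{hpv} with ideas of de Gois, Santos and Vieira \cite{gsv}, and they supply the noise-tolerant Bell tests asked for in \cite{gsv}.
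\end{abstract}

\maketitle

\section{Introduction}

The detection loophole was pointed out by Pearle \cite{pearle}. If each detector in a Bell experiment responds only with probability $\eta$, then a local hidden variable may decide when to keep it silent, and in this way imitate quantum correlations. The efficiency below which this is possible, whatever the measurements, is the \emph{critical efficiency} of the state. In this paper we ask whether a system of fixed dimension can have critical efficiency zero.

Eberhard \cite{eberhard} showed that with two qubits any $\eta>2/3$ suffices for a violation. With two ququarts, V\'ertesi, Pironio and Brunner \cite{vpb} reached approximately $0.618$. Massar \cite{massar} obtained efficiencies tending to zero by letting the local dimension $d$ tend to infinity, and later constructions \cite{marton,miklin,xu} also let the dimension grow. Massar gave in addition a heuristic argument, based on the simulation protocol of \cite{mbcc}, that a local model should exist whenever $\eta$ is below a quantity of order $2^{-6d}d^{-3d}$. Gisin and Gisin \cite{gisin} had found such a model for projective measurements on the singlet. Massar and Pironio \cite{mp} looked for one in every dimension, and found a model which reproduces maximally entangled states approximately, with an efficiency that tends to zero with the error.

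We settle the problem of an exact model. If one of the two local dimensions is at most three, then the critical efficiency is at least $1/60$, for all states and all measurements. On the other hand, every pure state of Schmidt rank at least four has critical efficiency zero. In particular, two copies of any entangled pure state are non-local under any amount of loss short of total loss.

Our starting point is the notion of a \emph{quantum team} \cite{hpv}. This is a table in which some entries are indeterminate, and in which the probability of an event is computed among the rows that determine it. A local model with inefficient detectors is a quantum team with a prescribed proportion of determinate entries. The completeness proof of \cite{hpv} builds a team by treating the large supports first, and then gluing on rows with smaller support, which correct the marginals without disturbing what has been done. We use this method for qutrits, where the main work is to keep the marginals small enough for the gluing to be possible. In higher dimensions we show that no positive proportion can be prescribed. Like the logical Bell inequalities of \cite{ah}, our inequalities are proved for a single row and then averaged.

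The closest earlier work is that of de Gois, Santos and Vieira \cite{gsv}, which was strengthened by Castellano, Sekatski and Brunner \cite{csb}. It is shown there that qutrits can be simulated exactly with bounded classical communication and that ququarts cannot. We take two things from \cite{gsv}. One is an integral formula for qutrits. The other is the idea that in dimension four, averaging over orthogonal vectors gains two derivatives, which is incompatible with the quadratic vanishing of quantum probabilities. Protocols and lossy local models have the same product form \cite{massar,llr}, so the argument of \cite{gsv} also excludes measurable lossy models for the continuum of all measurements on maximally entangled ququarts. We have not seen this consequence stated, but the underlying phenomenon is theirs.

That argument takes a derivative of exact probabilities, and finding explicit Bell tests with some tolerance to noise is left open in \cite{gsv}. We give such tests here. They have $e^{O(1/\eta)}$ settings in dimension four and polynomially many in dimension five. The other new points are the bound for qutrits, which is uniform even over weakly entangled states, and the result for six separated qubits.

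\section{Notation}

All quantum systems are finite-dimensional. An \emph{effect} is an operator $E$ with $0\leq E\leq 1$, and a \emph{measurement} is a finite family of effects with sum $1$. If two states are at trace distance at most $\varepsilon$, then their probabilities for any effect differ by at most $\varepsilon$.

We write $t_+=\max(t,0)$, and we use $[S]$ for the truth value, $0$ or $1$, of a statement $S$. For $a,x\in\C^r$ we let $a\cdot x=\sum_j a_jx_j$. The volume of $K\subseteq\R^m$ is $|K|$, and the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to Lebesgue measure. The Sobolev space of functions with $r$ derivatives in $L^2$ is $H^r$. Elements of $H^r(\R)$, $r\geq1$, are taken to be continuous.

\section{Lossy Teams}

Suppose $N$ parties share a state and each of them has finitely many measurements. We regard each measurement $v$ as a variable ranging over its outcomes. A \emph{context} is a set $U$ of variables containing at most one from each party. Quantum mechanics gives a distribution $d_U$ on the assignments to each context, and we call $U\mapsto d_U$ the \emph{probability table} of the experiment.

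\begin{definition}[Quantum team \cite{hpv}]
A \emph{quantum team} is a probability space $(\Omega,P)$ together with a measurable function $\tau$ which gives for each \emph{row} $\omega\in\Omega$ an assignment $\tau(\omega)$ to some of the variables. Let
\[ \Omega_U=\{\omega\in\Omega : U\subseteq\dom\tau(\omega)\}. \]
The \emph{associated table} gives for each context $U$ the distribution of $\tau(\omega)\restriction U$ conditional on $\Omega_U$.
\end{definition}

In \cite{hpv} the variables are binary and $\Omega$ is finite with the uniform measure. It is proved there that every table with rational entries is associated with some team. The picture changes when we prescribe how often entries are determinate.

\begin{definition}[Efficiency]
Let $0<\eta\leq1$. A quantum team has \emph{efficiency} $\eta$ if $P(\Omega_U)=\eta^{|U|}$ for every context $U$. A table is \emph{$\eta$-local} if it is associated with a team of efficiency $\eta$. The \emph{critical efficiency} of a state is the supremum of the $\eta$ for which all its tables are $\eta$-local, and is $0$ if there is no such $\eta$.
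\end{definition}

Read a row as a hidden variable and an indeterminate entry as a silent detector, as in the prism models of Fine \cite{fine}. By inclusion and exclusion, a table is $\eta$-local exactly when the experiment in which the detectors respond independently with probability $\eta$ has a local model, with silence counted as an additional outcome. This is the definition used in \cite{massar,mp}.

It is convenient to let a row choose its entries at random. A \emph{response} for a variable $v$ on a measure space $\Omega$ is a family of measurable functions $r_{v,o}\geq0$, one for each outcome $o$, with $\sum_o r_{v,o}\leq1$. The next lemma is the gluing step of \cite[Section~7]{hpv}, with an account kept of the weights.

\begin{lemma}[Gluing]\label{gluing}
Consider a table for two parties. Suppose there are responses on a measure space $(\Omega,\mu)$ with $\mu(\Omega)\leq1-2\eta$ such that
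\[ \int r_{v,o}\,r_{v',o'}\,d\mu=\eta^2 d_{\{v,v'\}}(o,o'), \qquad \int r_{v,o}\,d\mu\leq\eta\, d_{\{v\}}(o) \]
for all two-element contexts $\{v,v'\}$, all variables $v$ and all outcomes. Then the table is $\eta$-local.
\end{lemma}

\begin{proof}
Add three points to $\Omega$, of weights $\eta$, $\eta$ and $1-2\eta-\mu(\Omega)$. At the first point Bob's responses are $0$, and Alice's are
\[ d_{\{v\}}(o)-\eta^{-1}\int_\Omega r_{v,o}\,d\mu. \]
These numbers are non-negative and their sum over $o$ is at most $1$. At the second point the roles are exchanged, and at the third all responses are $0$. We now have a probability space on which the joint integrals are as before and each $r_{v,o}$ has integral exactly $\eta\,d_{\{v\}}(o)$.

To draw a row, first draw a point $\omega$. Then, independently for each $v$, give $v$ the value $o$ with probability $r_{v,o}(\omega)$, and leave it indeterminate with the remaining probability. This team is as required.
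\end{proof}

\section{Teams for Qutrits}

The following is a symmetric form of a formula of de Gois, Santos and Vieira. We include a short proof.

\begin{lemma}[\cite{gsv}]\label{formula}
There are a measure space $(\Lambda,\pi)$ of total mass $18$ and measurable functions $A_x,B_x:\Lambda\to\{0,1\}$, for unit vectors $x\in\C^3$, such that
\[ \int A_xB_y\,d\pi=|\langle x|y\rangle|^2, \qquad \int A_x\,d\pi=\int B_y\,d\pi=4. \]
\end{lemma}

\begin{proof}
Let $\nu$ be the measure on $[0,1]^2$ which is the sum of the uniform probability on the segment $u+v=1$ and four times Lebesgue measure on the triangle $u+v\geq1$. It has mass $3$, and for $a,b\in[0,1]$,
\[ \nu\{u<a,\ v<b\}=w_++2w_+^2, \qquad w=a+b-1. \]
Let $h$ be a uniformly random unit vector of $\C^3$, and let $\pi$ be six times the product of the law of $h$ and $\nu$. Put $a=|\langle x|h\rangle|^2$, $b=|\langle y|h\rangle|^2$, $A_x=[u<a]$ and $B_y=[v<b]$.

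Let $c=|\langle x|y\rangle|$. Then $w$ is the expectation in $h$ of $\ket{x}\bra{x}+\ket{y}\bra{y}-1$, which has eigenvalues $c,-c,-1$. So $w\leq c$, which settles the case $c=0$. The squared moduli of the coordinates of $h$ are uniformly distributed on a triangle. Hence $\Pr(w>t)=(c-t)^2/(2c(1+c))$ for $0\leq t<c$, and
\[ \int A_xB_y\,d\pi=6\int_0^c(1+4t)\frac{(c-t)^2}{2c(1+c)}\,dt=c^2. \]
Finally $\int A_x\,d\pi=6\,\mathbb{E}(a+2a^2)=6(\frac13+\frac26)=4$, and likewise for $B_y$.
\end{proof}

This is not yet enough for gluing. In a weakly entangled state some outcomes have arbitrarily small probability, and Lemma~\ref{gluing} requires the corresponding responses to be proportionally small. We therefore sort outcomes by their probability, and use the formula from the side of the less likely outcome.

\begin{theorem}[Qutrits]\label{qutrits}
Let $\rho$ be a mixture of bipartite pure states of Schmidt rank at most three. Then every table of $\rho$ is $\eta$-local for every $\eta\leq1/60$.
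\end{theorem}

\begin{proof}
A mixture of $\eta$-local tables is $\eta$-local, so let the state be a unit vector $\psi$. Compress all measurements to the supports of the two reduced states, and regard these supports as subspaces of $\C^3$. For unit vectors $\alpha$ and $\beta$ in Alice's and Bob's support, write
\[ (\bra{\alpha}\otimes1)\psi=\sqrt{m(\alpha)}\,\alpha', \qquad (1\otimes\bra{\beta})\psi=\sqrt{m(\beta)}\,\beta', \]
where $\alpha',\beta'$ are unit vectors and $m(\alpha),m(\beta)\in(0,1]$. Then
\[ Q(\alpha,\beta):=|\langle\alpha\otimes\beta|\psi\rangle|^2=m(\alpha)|\langle\alpha'|\beta\rangle|^2=m(\beta)|\langle\alpha|\beta'\rangle|^2. \]
Let $T=\{1,\frac12,\frac14,\ldots\}$. The \emph{level} $\ell(\alpha)$ is the element of $T$ with $m(\alpha)\leq\ell(\alpha)<2m(\alpha)$, and $\ell(\beta)$ is defined in the same way.

Let $(\Omega,\mu_0)$ be the disjoint union, over $t\in T$, of two copies of $(\Lambda,t\pi)$. Its mass is $72$. On the first copy belonging to $t$ put
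\[ f_\alpha=[\ell(\alpha)=t]\,\frac{m(\alpha)}{t}\,A_{\alpha'}, \qquad g_\beta=[\ell(\beta)\geq t]\,B_\beta, \]
and on the second put
\[ f_\alpha=[\ell(\alpha)>t]\,A_\alpha, \qquad g_\beta=[\ell(\beta)=t]\,\frac{m(\beta)}{t}\,B_{\beta'}. \]
These functions take values in $[0,1]$. By Lemma~\ref{formula},
\begin{equation}\label{joint}
\int f_\alpha g_\beta\,d\mu_0=Q(\alpha,\beta)\bigl([\ell(\beta)\geq\ell(\alpha)]+[\ell(\alpha)>\ell(\beta)]\bigr)=Q(\alpha,\beta).
\end{equation}
Moreover
\begin{equation}\label{single}
\int g_\beta\,d\mu_0=4\sum_{t\leq\ell(\beta)}t+4m(\beta)=8\ell(\beta)+4m(\beta)\leq20\,m(\beta),
\end{equation}
and in the same way $\int f_\alpha\,d\mu_0\leq20\,m(\alpha)$.

Let $v=(E_o)_o$ be a measurement of Alice. Take spectral decompositions $E_o=\sum_kw_{ok}\ket{\alpha_{ok}}\bra{\alpha_{ok}}$. Taking traces shows that $\sum_{o,k}w_{ok}\leq3$, so
\[ r_{v,o}=\frac13\sum_kw_{ok}f_{\alpha_{ok}} \]
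is a response. Define Bob's responses from the $g_\beta$ in the same way, and let $\mu=9\eta^2\mu_0$. The equality required in Lemma~\ref{gluing} follows from \eqref{joint}. By \eqref{single} and its analogue for Alice,
\[ \int r_{v,o}\,d\mu\leq60\eta^2d_{\{v\}}(o)\leq\eta\,d_{\{v\}}(o) \]
for both parties. Finally $\mu(\Omega)=648\eta^2\leq0.18\leq1-2\eta$. Thus Lemma~\ref{gluing} applies.
\end{proof}

\section{Bell Inequalities for Lossy Teams}

If two outcomes have joint probability zero in a table, then almost no row of a team for that table contains both, however many entries are indeterminate. We call such a pair \emph{forbidden}. In the experiments below, moving one member of a forbidden pair by a distance $s$ gives a pair of probability of order $s^2$. We shall see that a row with few forbidden pairs contains too few of these displaced pairs.

\begin{definition}[Test]\label{test}
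Let $r\in\{2,3\}$. A \emph{test of order $r$} for a bipartite state $\rho$ consists of a cube $K=[-R,R]^m$, effects $E_p$ of Alice and $E'_q$ of Bob for $p,q\in K$, a Lipschitz function $F:K\times K\to\C$, a Borel probability measure $\sigma$ on $K\times K$, and constants $0<c\leq1$ and $C$, subject to the following conditions. Here $e$ is the first coordinate vector of $\R^m$.
\begin{enumerate}[A)]
\item $\tr\rho(E_p\otimes E'_q)=|F(p,q)|^2$ for all $p,q\in K$.
\item For $(p,q)$ in the support of $\sigma$ and $0\leq s\leq c$, we have $p-se\in K$, $F(p,q)=0$ and $|F(p-se,q)|\geq cs$.
\item For every Borel function $g:K\to[0,1]$, the first marginal of the measure $g(q)\,d\sigma(p,q)$ has a density $\varphi\in L^2(\R^m)$, and the distributional derivative $\partial_1^r\varphi$ is in $L^2$ with $\|\partial_1^r\varphi\|_2\leq C\|g\|_2$.
\end{enumerate}
\end{definition}

Tests will be constructed in the next section. For Borel functions $f,g:K\to[0,1]$, extended by $0$ outside $K$, let
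\[ h_s(f,g)=\int f(p-se)\,g(q)\,d\sigma(p,q). \]
If $f$ and $g$ indicate the outcomes present in a row, then $h_0$ counts its forbidden pairs and $h_s$ counts its displaced pairs. To compare the two we need two lemmas on non-negative functions of one variable.

\begin{lemma}\label{second}
Let $\varphi\in H^2(\R)$ and $f\in L^2(\R)$ be non-negative. Then
\[ \int_\R\int_0^\infty f(u-s)\bigl(\varphi(u)-3\varphi(u-s)\bigr)_+\frac{ds}{s^3}\,du\leq36\,\|f\|_2\|\varphi''\|_2. \]
\end{lemma}

\begin{proof}
The argument is in the spirit of the classical estimate for Marcinkiewicz integrals. Let $Mv(u)=\sup_{s>0}\frac1s\int_{u-s}^u|v|$. The maximal theorem of Hardy and Littlewood \cite{hl} states that $\|Mv\|_2\leq2\|v\|_2$. We have
\[ \varphi(u)-2\varphi(u-s)+\varphi(u-2s)=\int_{-s}^s(s-|t|)\varphi''(u-s+t)\,dt\leq2s^2M\varphi''(u). \]
Since $\varphi(u-2s)\geq0$, it follows that
\[ \varphi(u)>3\varphi(u-s)\quad\Rightarrow\quad0<\varphi(u)<6s^2M\varphi''(u). \]

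Fix $u$ with $M\varphi''(u)<\infty$. Either the integrand vanishes for all $s$, or we can define $s_0>0$ by $\varphi(u)=6s_0^2M\varphi''(u)$, and then the integrand vanishes for $s\leq s_0$. In the second case we use $s^{-3}=3\int_s^\infty t^{-4}dt$ to bound the inner integral by
\[ \varphi(u)\int_{s_0}^\infty f(u-s)\frac{ds}{s^3}\leq3\varphi(u)\int_{s_0}^\infty\frac{t\,Mf(u)}{t^4}\,dt=9\,Mf(u)\,M\varphi''(u). \]
Now integrate over $u$, and apply the Cauchy--Schwarz inequality and the maximal theorem.
\end{proof}

\begin{lemma}\label{third}
Let $\varphi\in H^3(\R)$ be non-negative with compact support, and let $s>0$. Then
\[ \int_\R\bigl(\varphi(u)-3\varphi(u-s)\bigr)_+du\leq2s^3\|\varphi'''\|_1. \]
\end{lemma}

\begin{proof}
Let $(a_j)_{j\in\mathbb{Z}}$ be a finitely supported sequence of non-negative numbers, and let $D_j=a_{j+1}-2a_j+a_{j-1}$. We first show that
\begin{equation}\label{discrete}
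\sum_j(a_{j+1}-3a_j)_+\leq2\sum_k|D_{k+1}-D_k|.
\end{equation}
Call $j$ \emph{steep} if $a_{j+1}>3a_j$. For steep $j$, let $i=i(j)$ be the largest index below $j$ with $a_{i-1}\leq a_i$. There are two cases.
\smallskip

\noindent\emph{Case 1).} $i=j-1$. Then $D_i\leq a_j-a_i\leq a_j$.
\smallskip

\noindent\emph{Case 2).} $i<j-1$. Then $a_{i+1}<a_i$ by the maximality of $i$, and so $D_i\leq0\leq a_j$.
\smallskip

\noindent Since $D_j\geq a_{j+1}-2a_j$, in both cases we get
\[ a_{j+1}-3a_j\leq D_j-D_i\leq\sum_{i(j)\leq k<j}|D_{k+1}-D_k|. \]
A given $k$ occurs in this sum for at most two steep $j$. Indeed, if $k<j_1<j_2<j_3$ and $j_1,j_2,j_3$ are steep, then $j_1+1<j_3$ and $a_{j_1}\leq a_{j_1+1}$, so $i(j_3)\geq j_1+1>k$. This proves \eqref{discrete}.

Apply \eqref{discrete} to $a_j=\varphi(u+js)$ and integrate over $0\leq u<s$. The left side becomes the integral in the statement. The right side becomes twice the $L^1$ norm of the third difference of $\varphi$ with step $s$. This difference is $\int_{[0,s]^3}\varphi'''(u+t_1+t_2+t_3)\,dt$, so its norm is at most $s^3\|\varphi'''\|_1$.
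\end{proof}

\begin{theorem}[Bell inequalities]\label{bell}
Consider a test of order $r$. Let $f,g:K\to[0,1]$ be Borel functions, and let $0<\delta<c$. If $r=2$, then
\begin{equation}\label{bell2}
\int_\delta^c\bigl(h_s(f,g)-3h_0(f,g)\bigr)\frac{ds}{s^3}\leq36\,C\,\|f\|_2\|g\|_2.
\end{equation}
If $r=3$, then
\begin{equation}\label{bell3}
h_\delta(f,g)-3h_0(f,g)\leq2C|K|^{1/2}\,\delta^3\,\|g\|_2.
\end{equation}
\end{theorem}

\begin{proof}
Let $\varphi$ be the density given by C). It is non-negative and vanishes outside $K$. By translation invariance of Lebesgue measure,
\[ h_s(f,g)-3h_0(f,g)=\int_{\R^m}f(p-se)\bigl(\varphi(p)-3\varphi(p-se)\bigr)\,dp. \]
On almost every line parallel to $e$, the function $\varphi$ agrees almost everywhere with an element of $H^r(\R)$ whose $r$th derivative is $\partial_1^r\varphi$.

For $r=2$, apply Lemma~\ref{second} on each such line and use the Cauchy--Schwarz inequality in the remaining coordinates. For $r=3$, use $0\leq f\leq1$, apply Lemma~\ref{third} on each line, and note that $\|\partial_1^3\varphi\|_1\leq|K|^{1/2}\|\partial_1^3\varphi\|_2$.
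\end{proof}

Since $2\|f\|_2\|g\|_2\leq\int f+\int g$, averaging \eqref{bell2} over the rows of a team bounds a linear combination of coincidence probabilities by a linear combination of single probabilities. To get finitely many settings we use step functions. The next lemma does this and compares the result with the quantum probabilities.

\begin{lemma}\label{violation}
For every test of order $r$ there are constants $c_1,C_1>0$ with the following property. For each $0<\delta<c$ there is a finite set $G=G_0^m\subseteq K$, with $G_0$ of size at most $C_1/\delta$, for which the following holds. Let $(\Omega,\mu)$ be a finite measure space, and let $f_p,g_q:\Omega\to[0,1]$ be measurable functions such that for all $p,q\in G$,
\[ \Bigl|\int f_pg_q\,d\mu-|F(p,q)|^2\Bigr|\leq\frac{c^2\delta^2}{32}, \qquad \int f_p\,d\mu\leq W, \qquad \int g_q\,d\mu\leq W. \]
Then $W\geq c_1\ln(c/\delta)$ if $r=2$, and $\sqrt{W\mu(\Omega)}\geq c_1/\delta$ if $r=3$.
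\end{lemma}

\begin{proof}
As $F$ is Lipschitz, there are a grid $G$ of the stated size and a Borel map $p\mapsto\overline{p}$ from $K$ to $G$ such that
\[ |F(\overline{p},\overline{q})-F(p,q)|\leq c\delta/4 \qquad\text{for all } p,q\in K. \]
For $\omega\in\Omega$ let $f^\omega(p)=f_{\overline{p}}(\omega)$ and $g^\omega(q)=g_{\overline{q}}(\omega)$. Then
\begin{equation}\label{norms}
\int\|f^\omega\|_2^2\,d\mu\leq W|K|, \qquad \int\|g^\omega\|_2^2\,d\mu\leq W|K|.
\end{equation}

Let $\delta\leq s\leq c$, and let $(p,q)$ be in the support of $\sigma$. By B), we have $|F(\overline{p-se},\overline{q})|\geq3cs/4$ and $|F(\overline{p},\overline{q})|\leq cs/4$. Therefore
\[ \int\bigl(h_s(f^\omega,g^\omega)-3h_0(f^\omega,g^\omega)\bigr)\,d\mu\geq\Bigl(\frac9{16}-\frac3{16}-\frac4{32}\Bigr)c^2s^2=\frac{c^2s^2}4. \]
Now integrate \eqref{bell2} or \eqref{bell3} with respect to $\mu$, and use \eqref{norms} and the Cauchy--Schwarz inequality. We obtain, respectively,
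\[ \frac{c^2}4\ln\frac c\delta\leq36\,C|K|\,W \qquad\text{and}\qquad \frac{c^2\delta^2}4\leq2C|K|\,\delta^3\sqrt{W\mu(\Omega)}. \]
So we may take $c_1=c^2/(144\,C|K|)$.
\end{proof}

\section{Critical Efficiency}

We now construct tests. Identify $\R^{2r+2}$ with $\C\times\C^r$, and write $p=(y,x)$ and $q=(b,a)$, the first real coordinate of $p$ being $\re y$. Let
\[ \Psi_r(p,q)=y+b+a\cdot x. \]

\begin{lemma}\label{radon}
Let $r\in\{2,3\}$, $K=[-3,3]^{2r+2}$ and $F=\kappa\Psi_r$ with $\kappa>0$. Then there are $\sigma$, $c$ and $C$ satisfying B) and C) of Definition~\ref{test}.
\end{lemma}

\begin{proof}
Choose $x$, $a$ and $b$ independently and uniformly in the Euclidean unit balls of $\C^r$, $\C^r$ and $\C$, and put $y=-b-a\cdot x$. Let $\sigma$ be the law of $(p,q)$. On its support $|y|\leq2$ and $F(p-se,q)=-\kappa s$. So B) holds with $c=\min(1,\kappa)$.

Condition C) is the classical Plancherel formula for the complex Radon transform, which we recall. Let $V$ be the product of the volumes of the three balls, and let $\tilde g=V^{-1}g\cdot[\,|a|\leq1,\ |b|\leq1\,]$. The density in C) is the bounded, compactly supported function
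\[ \varphi(y,x)=[\,|x|\leq1\,]\int\tilde g(-y-a\cdot x,a)\,da. \]
Put $\Gamma(\xi,\zeta)=\iint\tilde g(b,a)e^{2\pi i\re(\xi b+\zeta\cdot a)}\,db\,da$. Then for $\xi\in\C$,
\[ \int\varphi(y,x)e^{-2\pi i\re(\xi y)}\,dy=[\,|x|\leq1\,]\,\Gamma(\xi,\xi x). \]
The map $x\mapsto\xi x$ on $\C^r$ has real Jacobian $|\xi|^{2r}$. Using Plancherel's theorem twice, we get
\[ \|\partial_1^r\varphi\|_2^2\leq(2\pi)^{2r}\iint|\xi|^{2r}|\Gamma(\xi,\xi x)|^2\,dx\,d\xi=(2\pi)^{2r}\|\tilde g\|_2^2. \]
So C) holds with $C=(2\pi)^r/V$.
\end{proof}

\begin{theorem}[Dichotomy]\label{main}
Let $\psi$ be a bipartite pure state of Schmidt rank $d$.
\begin{enumerate}[i)]
\item If $d\leq3$, then the critical efficiency of $\psi$ is at least $1/60$.
\item If $d\geq4$, then it is $0$. More precisely, there is a constant $L=L(\psi)$ such that for every $0<\eta\leq1$ there are at most $e^{L/\eta}$ two-outcome projective measurements for each party whose table is not $\eta$-local. The same measurements work for every state within trace distance $e^{-L/\eta}$ of $\psi$.
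\item If $d\geq5$, then ii) holds with $L\eta^{-12}$ measurements and trace distance $\eta^3/L$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item i) is contained in Theorem~\ref{qutrits}. Let $r=2$ for ii) and $r=3$ for iii), so that $d\geq r+2$. Write $\psi=\sum_{j<d}\lambda_j\ket{j}\ket{j}$ with all $\lambda_j>0$. For $p,q\in K=[-3,3]^{2r+2}$ define linear functionals
\[ \alpha_p=\gamma\Bigl(y\bra0+\bra1+\sum_{j=1}^rx_j\bra{j+1}\Bigr), \qquad \beta_q=\gamma\Bigl(\frac{\bra0}{\lambda_0}+\frac{b\bra1}{\lambda_1}+\sum_{j=1}^r\frac{a_j\bra{j+1}}{\lambda_{j+1}}\Bigr), \]
where $\gamma>0$ is so small that all of them have norm at most $1$. Then $(\alpha_p\otimes\beta_q)\psi=\gamma^2\Psi_r(p,q)$. By Lemma~\ref{radon}, the effects $E_p=\alpha_p^*\alpha_p$ and $E'_q=\beta_q^*\beta_q$ give a test of order $r$. Write $E_p=w_p\Pi_p$ and $E'_q=w'_q\Pi'_q$, where $\Pi_p,\Pi'_q$ are rank-one projections and $w_p,w'_q\in(0,1]$.

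Let $G$ be the grid of Lemma~\ref{violation}, for a value of $\delta$ to be chosen below. Give Alice the measurements $(\Pi_p,1-\Pi_p)$ and Bob the measurements $(\Pi'_q,1-\Pi'_q)$, for $p,q\in G$. Let $\rho$ be within trace distance $c^2\delta^2/32$ of $\psi$, and suppose its table is associated with a team $(\Omega,P,\tau)$ of efficiency $\eta$. Put
\[ f_p(\omega)=w_p\,[\tau(\omega)\text{ gives Alice's measurement }p\text{ its first outcome}], \]
define $g_q$ likewise for Bob, and let $\mu=\eta^{-2}P$. Then
\[ \int f_pg_q\,d\mu=\tr\rho(E_p\otimes E'_q), \]
so the hypotheses of Lemma~\ref{violation} hold with $W=\eta^{-1}$ and $\mu(\Omega)=\eta^{-2}$.
\smallskip

\noindent\emph{Case $r=2$).} The lemma gives $\eta^{-1}\geq c_1\ln(c/\delta)$. This is false for $\delta=c\exp(-2/(c_1\eta))$. Each party has at most $(C_1/\delta)^6$ measurements, and ii) follows.
\smallskip

\noindent\emph{Case $r=3$).} The lemma gives $\eta^{-3/2}\geq c_1/\delta$. This is false for $\delta=\frac12\min(c,c_1)\eta^{3/2}$. Each party has at most $(C_1/\delta)^8$ measurements, and iii) follows.
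\end{proof}

Together with Theorem~\ref{qutrits}, this answers the question from which we started.

\begin{corollary}
There is an $\eta>0$ such that all tables of all states on $\C^{d_A}\otimes\C^{d_B}$ are $\eta$-local if and only if $\min(d_A,d_B)\leq3$.
\end{corollary}

The same inequalities give the Bell tests asked for in \cite{gsv}. Here the detectors are perfect, and a protocol may use shared randomness and any number of rounds in both directions.

\begin{corollary}
Let $\psi$ have Schmidt rank at least four. For all small $\varepsilon>0$ there is a table of $\psi$, with $O(\varepsilon^{-3})$ two-outcome measurements for each party, such that any classical protocol reproducing its entries to within $\varepsilon$ exchanges at least $\log_2\log_2(1/\varepsilon)-O(1)$ bits in the worst case. If the rank is at least five, then $O(\varepsilon^{-4})$ measurements force $\frac12\log_2(1/\varepsilon)-O(1)$ bits.
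\end{corollary}

\begin{proof}
Use the measurements of the last proof, with $\varepsilon=c^2\delta^2/32$. Consider a protocol with $k$ bits, and regard all its randomness as shared. For each value of the randomness there are at most $2^k$ transcripts. The pairs $(p,q)$ which lead to a given transcript, and to the first outcome on both sides, form a product set $S\times S'$.

Let $\Omega$ consist of the pairs of a random value and a transcript, with counting measure on the transcripts. Put $f_p=w_p[p\in S]$ and $g_q=w'_q[q\in S']$. Then Lemma~\ref{violation} applies with $W=2^k$ and $\mu(\Omega)\leq2^k$.
\end{proof}

We now pass to many parties, each holding a single qubit. The polynomial $\Psi_r$ has degree one in each of its variables, and so it is the amplitude of a state of $2r+2$ qubits against product vectors. For $r=2$ and $r=3$ these states are
\begin{align*}
\psi_6&=\tfrac12\bigl(\ket{100\,000}+\ket{000\,100}+\ket{010\,010}+\ket{001\,001}\bigr),\\
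\psi_8&=\tfrac1{\sqrt5}\bigl(\ket{1000\,0000}+\ket{0000\,1000}+\ket{0100\,0100}\\
&\qquad\qquad+\ket{0010\,0010}+\ket{0001\,0001}\bigr).
\end{align*}
For these two states Lemma~\ref{radon} is enough. For a general state we use the following case of H\"ormander's $L^2$ theorem for Fourier integral operators associated with a local canonical graph \cite[Section~25.3]{hormander}.

\begin{fact}\label{fio}
Let $\Phi:\R^m\times\R^m\to\R^k$ be smooth, and let $\chi$ be a smooth function of compact support on $\R^m\times\R^m$. Suppose that at every zero of $\Phi$ in the support of $\chi$, and for every non-zero $\xi\in\R^k$, the matrix
\[ \begin{pmatrix}0&\partial_q\Phi\\(\partial_p\Phi)^{T}&\partial_p\partial_q(\xi\cdot\Phi)\end{pmatrix} \]
is invertible. Then the operator with kernel $\chi(p,q)\,\delta_0(\Phi(p,q))$, where $\delta_0$ is the Dirac measure, is bounded from $L^2(\R^m)$ to $H^{(m-k)/2}(\R^m)$.
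\end{fact}

\begin{theorem}[Qubits]\label{qubits}
Let each party hold one qubit.
\begin{enumerate}[i)]
\item The state $\psi_6$ has critical efficiency $0$. So does almost every pure state of $N$ qubits, for each $N\geq6$.
\item There is a constant $L$ such that for every $0<\eta\leq1$ there are at most $L\eta^{-12}$ projective measurements on each of eight qubits whose table is not $\eta$-local, for any state within trace distance $\eta^{12}/L$ of $\psi_8$.
\end{enumerate}
\end{theorem}

\begin{proof}
i) Let $\psi$ be a state of $N$ qubits, and put
\[ \Psi(z_1,\ldots,z_6)=\Bigl(\bigotimes_{j=1}^6(\bra0+z_j\bra1)\otimes\bra0^{\otimes(N-6)}\Bigr)\psi. \]
Let $p=(y,x)=(z_1,z_2,z_3)$ and $q=(z_4,z_5,z_6)$. We can write $\Psi=yS(x,q)+S_0(x,q)$ with polynomials $S$ and $S_0$. If $S(0,0)\neq0$, let $z^*$ be the zero of $\Psi$ with $x=0$ and $q=0$. Consider the determinant of complex derivatives
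\[ D=\det\begin{pmatrix}0&\partial_q\Psi\\(\partial_p\Psi)^T&\partial_p\partial_q\Psi\end{pmatrix}. \]
The value $D(z^*)$ is a homogeneous rational function of the coefficients of $\psi$, and it equals $-1$ when $\Psi=\Psi_2$. So $S(0,0)\neq0$ and $D(z^*)\neq0$ for $\psi_6$ and for almost every $\psi$. Fix such a state.

Let $\chi\geq0$ be smooth with $\chi(z^*)>0$, and with compact support on which $S$ and $D$ do not vanish. Let $\sigma=\chi\,\delta_0(\Psi)$. This is the measure $\chi|S|^{-2}dx\,dq$ on the graph $y=-S_0/S$, and we scale $\chi$ so that it has mass $1$. Take a cube $K$ such that $p-se$ and $q$ lie in $K$ whenever $(p,q)$ is in the support of $\chi$ and $0\leq s\leq1$.

Group the first three qubits as Alice and the others as Bob. Choose $\gamma>0$ so that the functionals $\gamma(\bra0+z_j\bra1)$ have norm at most $1$ on $K\times K$. Let $E_p$ and $E'_q$ be the tensor products of the corresponding single-qubit effects, with $\ket0\bra0$ on the last $N-6$ qubits. Then A) holds with $F=\gamma^6\Psi$. Condition B) holds because $\Psi(p-se,q)=-sS(x,q)$ on the support of $\sigma$.

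For C) we use Fact~\ref{fio} with $m=6$, $k=2$ and $\xi\cdot\Phi=\re(\xi\Psi)$, where $\xi\in\C$. The real matrix in the Fact represents the real part of a complex bilinear form on $\C^4$ of determinant $\xi^2D$. Hence it is invertible, and the operator gains two derivatives. The second marginal of $\sigma$ has a bounded density, so by approximation the operator sends every bounded Borel $g$ to the first marginal of $g\,d\sigma$. Thus we have a test of order $2$.

Let $G=G_0^6$ be the grid of Lemma~\ref{violation}. Give each of the first six parties the projective measurements whose first outcome corresponds to $\bra0+z\bra1$, for $z\in G_0+iG_0$. Give the other parties the measurement with $z=0$. Write $E_p=w_p\Pi_p$ and $E'_q=w'_q\Pi'_q$ as before. Suppose the table is associated with a team of efficiency $\eta$. Let $f_p$ be $\eta^{N-6}w_p$ on the rows which give the first outcome to all three measurements making up $p$, and $0$ elsewhere. Let $g_q$ be $w'_q$ on the rows which do so for Bob's $N-3$ measurements, and $0$ elsewhere.

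With $\theta=\eta^{N-3}$ and $\mu=\theta^{-2}P$ we have $\int f_pg_q\,d\mu=|F(p,q)|^2$, and we may take $W=\theta^{-1}$. For small $\delta$ this contradicts Lemma~\ref{violation}.

ii) Split the qubits of $\psi_8$ into the first four and the last four, and use product effects of the same form. The amplitude is a positive multiple of $\Psi_3$, so Lemma~\ref{radon} gives a test of order $3$. Define both $f_p$ and $g_q$ as $g_q$ was defined above, and let $\theta=\eta^4$. As in the proof of Theorem~\ref{main}, we get a contradiction when $\delta$ is a small multiple of $\theta^{3/2}=\eta^6$. Each qubit has at most $(C_1/\delta)^2$ measurements, and the admissible trace distance is $c^2\delta^2/32$.
\end{proof}

\begin{remark}
Powers of $\eta$ cannot be avoided in Theorem~\ref{main}~iii). Every bipartite table with $M$ measurements for each party is $2/(M+1)$-local \cite[Theorem~1]{mp}. Also, every table of the maximally entangled state of dimension $d$ is within $\varepsilon$ of an $\eta$-local table for $\eta=(\varepsilon/4d)^{2(d-1)}$ \cite[Theorem~4]{mp}. We make no claim that our exponents or the constant $1/60$ are optimal, and our tests are far too large to serve as experimental proposals.
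\end{remark}

\begin{remark}
In dimension four the Radon transform gains exactly two derivatives, and this is why our violation grows only logarithmically with the number of settings. With fewer than six qubits, the smaller side of any bipartition has at most two qubits, and our construction gains at most one derivative. We are left with the following.
\begin{quote}
\textbf{Open Question:} Do polynomially many settings in $1/\eta$ suffice for two ququarts? Is there a state of three, four or five separated qubits with critical efficiency zero?
\end{quote}
\end{remark}

\section{Conclusion}

We treated local models with inefficient detectors as quantum teams with a prescribed proportion of determinate entries, and determined the dimensions in which a positive proportion can always be prescribed. Up to Schmidt rank three, sorting the outcomes by probability and gluing gives teams of efficiency $1/60$. From Schmidt rank four on, and for almost all pure states of six qubits, finite Bell inequalities exclude every positive efficiency. So tolerance to arbitrary loss does not require growing dimension. A fixed system suffices, provided that the number of settings and the precision grow, and in dimension five polynomial growth is enough.

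\end{document}
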